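\documentclass[letterpaper]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\title{Quasiconformal maps of Schottky sets are quasisymmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Heinonen and Koskela showed that on Loewner spaces an infinitesimal bound on the distortion of a homeomorphism implies a global one. We prove this principle for all metric spaces that are quasisymmetric to a Schottky set in the $2$-sphere, with no assumption on area, on rectifiable curves, or on the separation of the complementary disks. In particular, every quasiconformal homeomorphism of the standard Sierpi\'nski carpet, or of the carpet boundary of a convex cocompact Kleinian group, is quasisymmetric. For carpets we also prove a local version.
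\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the passage from infinitesimal to global distortion bounds on fractals such as the Sierpi\'nski carpet. We begin with the history of the problem.

\subsection{Background}
Let $f\colon (X,d)\to (X',d')$ be a homeomorphism between metric spaces. For $x\in X$ and small $r>0$ put
\[
L_f(x,r)=\sup_{d(x,y)\le r} d'(f(x),f(y)),\qquad l_f(x,r)=\inf_{d(x,y)\ge r} d'(f(x),f(y)),
\]
and
\[
H_f(x)=\limsup_{r\to0}\frac{L_f(x,r)}{l_f(x,r)},\qquad h_f(x)=\liminf_{r\to0}\frac{L_f(x,r)}{l_f(x,r)}.
\]
The map $f$ is \emph{quasiconformal} if $H_f$ is bounded. It is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if
\[
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\le \eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z$. Quasisymmetric maps are clearly quasiconformal. The converse is known as the \emph{infinitesimal-to-global principle}. It is false on the line and on the circle, and it is true on the plane and the sphere by work of Gehring \cite{Geh60}. Heinonen and Koskela showed that in Euclidean spaces of dimension at least two a bound on $h_f$ suffices \cite{HK95}, and they extended the principle to Ahlfors regular Loewner spaces \cite{HK98}. Balogh, Koskela and Rogovin \cite{BKR07} treated $h_f$ in that setting.

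The Loewner condition requires an abundance of rectifiable curves, and most fractals from group theory and dynamics fail it in their natural metrics. The problem of finding other classes of spaces on which the principle holds is recorded in Kapovich's list \cite{Kap07}. See also the questions of Kleiner \cite{Kle06} and Bourdon--Kleiner \cite{BK13} on self-similar spaces and boundaries of hyperbolic groups. The basic test case is the standard Sierpi\'nski carpet. Certain carpets of positive area are Loewner \cite{MTW13}, but the standard one, with its Euclidean metric, is not. We know of no earlier proof of the principle for it, or for general carpet limit sets.

In contrast, \emph{quasisymmetric} maps of carpets are well understood. A \emph{Schottky set} is the complement in $\Chat$ of the union of at least three disjoint open disks, called its \emph{peripheral disks}. Their closures are allowed to touch. Bonk \cite{Bon11} proved that a carpet bounded by uniformly relatively separated uniform quasicircles is quasisymmetric to a Schottky set. Together with the rigidity theorem of Bonk--Kleiner--Merenkov \cite{BKM09}, this led to the classification of the quasisymmetries of square carpets \cite{BM13,BM20}, Julia sets \cite{BLM16} and group boundaries \cite{Mer14}. All these results start from a distortion bound that holds at a definite range of scales.

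Recently Ntalampekos \cite{Nta25} removed the separation assumption from Bonk's theorem. His key idea is that at most two disks can spoil a modulus estimate in a given annulus, and that these two disappear when the whole configuration is reflected across them. We use this idea to establish the infinitesimal-to-global principle.

\subsection{Main results}
We call a metric space $X$ an \emph{$\eta$-Schottky space} if there is an $\eta$-quasisymmetric homeomorphism $\phi$ from $X$ onto a Schottky set with the spherical metric. We regard $\phi$ as fixed, and call a set $E\subset X$ \emph{null} if $\phi(E)$ has area zero. For $H\ge1$ we consider the following hypothesis on a map $f$, which holds in particular if $H_f\le H$ everywhere:
\begin{equation}\label{Q}
h_f<\infty \text{ outside a countable set, and } h_f\le H \text{ outside a null set.}
\end{equation}

\begin{theorem}\label{main}
Let $X,X'$ be $\eta$-Schottky spaces and let $f\colon X\to X'$ be a homeomorphism satisfying \eqref{Q}. Then $f$ is $\theta$-quasi-M\"obius, where $\theta$ depends only on $\eta$ and $H$. In particular, $f$ is quasisymmetric.
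\end{theorem}

Quasi-M\"obius maps are recalled in Section \ref{sec:prelim}. They are needed for a quantitative statement already when $f$ is a M\"obius transformation. If $X$ itself is null, then \eqref{Q} asks for no uniform bound at all, and $\theta$ depends only on $\eta$.

A \emph{carpet} is a space homeomorphic to the standard Sierpi\'nski carpet. For carpets we also obtain the local form of the principle.

\begin{theorem}\label{local}
Let $X,X'$ be $\eta$-Schottky spaces that are carpets, and let $f$ be a homeomorphism between open subsets of $X$ and $X'$ satisfying \eqref{Q}. Then each point in the domain of $f$ has a neighborhood on which $f$ is $\theta$-quasisymmetric, where $\theta$ depends only on $\eta$ and $H$.
\end{theorem}

We state three consequences. Following \cite{Nta25}, a family of disjoint Jordan regions is \emph{$K$-pairwise circularizable} if any two of them can be mapped to two disks by a $K$-quasiconformal homeomorphism of $\Chat$.

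\begin{corollary}\label{cor:planar}
Let each of $S,S'\subset\Chat$ be the complement of the union of a $K$-pairwise circularizable family of at least three Jordan regions. Every homeomorphism $f\colon S\to S'$ with $h_f\le H$ is $\theta$-quasi-M\"obius, where $\theta$ depends only on $K$ and $H$.
\end{corollary}

This covers carpet Julia sets of subhyperbolic rational maps \cite{BLM16} and the fat gasket Julia sets of \cite{LN24}. For odd $p\ge3$, let $S_p$ be the self-similar carpet obtained by repeatedly deleting the middle square of a $p\times p$ grid.

\begin{corollary}\label{cor:square}
If $f\colon S_p\to S_q$ is a homeomorphism with $h_f<\infty$ outside a countable set, then $p=q$ and $f$ is an isometry.
\end{corollary}

\begin{corollary}\label{cor:groups}
Let $G,G'$ be hyperbolic groups whose boundaries, with visual metrics, are carpets that embed quasisymmetrically in $\Chat$. Every quasiconformal homeomorphism $\partial G\to\partial G'$ is quasisymmetric, and every quasiconformal homeomorphism between open subsets of $\partial G$ and $\partial G'$ is locally quasisymmetric.
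\end{corollary}

The embedding exists for convex cocompact Kleinian groups, and the Kapovich--Kleiner conjecture predicts that it always does. We make no claim about boundaries that do not embed in the sphere.

The next example shows that in Corollary \ref{cor:planar} it is not enough for the complementary regions to be quasidisks.

\begin{example}
Let $S=\{z:|\operatorname{Im}z|\le\pi/4,\ |z|\ge1/2\}\cup\{\infty\}$, which is a Schottky set, and let $f(z)=\sinh z$, $f(\infty)=\infty$. The complement of $f(S)$ consists of three quasidisks: one is bounded by an analytic curve and two by the branches of a hyperbola. We have $H_f=1$ at every finite point. Also $H_f(\infty)=1$, since $|f(z)|=(\frac12+o(1))e^{|z|}$ as $z\to\infty$ in $S$. The triples $(\infty,t,2t)$ with $t\to+\infty$ show that $f$ is not quasisymmetric.
\end{example}

\subsection{Proof outline}
We transport $f$ to a map between Schottky sets and extend it to a homeomorphism $F$ of the sphere. The extension maps peripheral disks to disks, but we know nothing about its behavior inside them. Primes denote images under $F$. Given $|x-y|\le|x-z|$, we must bound the logarithmic width $m$ of the annulus $A$ centered at $x'$ with radii $|x'-z'|$ and $|x'-y'|$.

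\subsubsection*{The argument without holes}
There is a family of concentric circles, of radii comparable to $|x-z|$, whose images all cross $A$. Heinonen and Koskela \cite{HK95} cover these circles by tiny balls with almost round images and compare lengths with areas. This gives $m\lesssim\sqrt m$. In Section \ref{sec:length} we show that their covering argument still accounts for the parts of the circles that lie in the Schottky set.

\subsubsection*{Holes and bridges}
The remaining parts of the circles lie in peripheral disks. As in Schramm's transboundary modulus \cite{Sch95}, we charge each disk the width of its image relative to $A$. If these widths are bounded, the estimate $m\lesssim\sqrt m$ survives. It is lost if one disk forms a bridge across most of $A$.

\subsubsection*{Removing the bridges}
Here we follow \cite{Nta25}. On a wide subannulus there are at most two bridges. We discard $F$ inside the corresponding disks and redefine it there by repeated reflection. The bridges are replaced by reflected copies of the Schottky set, on which the covering argument applies with the same constant, and by reflected copies of the other disks, which have bounded width.

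Reflection in all the peripheral disks is a classical tool for rigidity \cite{HS94,BKM09}, but it needs a globally defined map. Reflecting in only two small disks is what makes the local theorem accessible: the region where $f$ is undefined is enclosed in one more disk and is treated like the other holes.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
A \emph{disk} is an open subset of $\Chat$ bounded by a circle or a line, so it may be unbounded. \emph{M\"obius maps} are allowed to reverse orientation. For subsets of $\C$, the symbols $B(c,r)$, $\diam$ and $|\cdot|$ refer to Euclidean balls, diameter and area. Unbounded sets have infinite diameter. The letter $C$ denotes absolute constants, which may change from line to line.

\subsection{Quasi-M\"obius and quasisymmetric maps}
An embedding is \emph{$\theta$-quasi-M\"obius} if it sends each quadruple with cross ratio
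\[
t=\frac{d(a,c)\,d(b,e)}{d(a,e)\,d(b,c)}
\]
to a quadruple with cross ratio at most $\theta(t)$, where $\theta$ is a homeomorphism of $[0,\infty)$. On subsets of $\Chat$ the Euclidean and spherical metrics give the same class of maps, quantitatively. Quasisymmetric maps and quasi-M\"obius maps are each preserved under composition and inversion. We use the following standard facts.
\begin{enumerate}[label=(Q-\arabic*)]
\item\label{q1} Quasisymmetric maps, and quasiconformal homeomorphisms of $\Chat$, are quasi-M\"obius, quantitatively. A quasi-M\"obius map between bounded spaces is quasisymmetric. The last statement is quantitative if some triple of points and its image are separated by a definite fraction of the respective diameters \cite{Vai84}.
\item\label{q2} Let $g$ be an embedding of a path connected subset of $\C$ into $\C$. If $|x-y|\le|x-z|$ implies $|g(x)-g(y)|\le H_1|g(x)-g(z)|$, then $g$ is quasisymmetric with a distortion function depending only on $H_1$ \cite[Theorem 10.19]{Hei01}.
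\item\label{q3} Quasisymmetric images of doubling spaces are doubling, quantitatively \cite[Theorem 10.18]{Hei01}. Thus an $\eta$-Schottky space is doubling with a constant depending only on $\eta$.
\end{enumerate}

\subsection{Topology of Schottky sets}
A Schottky set $T$ is path connected, and so is its intersection with any disk. A Jordan curve in $T$ bounds a peripheral disk if and only if its complement in $T$ is connected. See \cite[Propositions 2.2 and 2.3]{BKM09}.

\begin{lemma}\label{lem:global}
Every homeomorphism $g\colon T\to T'$ between Schottky sets extends to a homeomorphism of $\Chat$ that maps peripheral disks onto peripheral disks.
\end{lemma}

\begin{proof}
By the characterization above, $g$ induces a bijection between the peripheral circles of $T$ and those of $T'$. Extend $g$ radially to each peripheral disk. The result is a bijection of $\Chat$. It is continuous because on either side only finitely many peripheral disks exceed any given spherical diameter.
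\end{proof}

In the local setting we also arrange that the base point lies on no peripheral circle.

\begin{lemma}\label{lem:local}
Let $T,T'$ be Schottky sets that are carpets, and let $g$ be a homeomorphism between relatively open subsets of $T$ and $T'$ with $g(0)=0$. There exist a Schottky set $T_1\supset T$, a disk $V=B(0,R)$, and a homeomorphism $F$ of $\Chat$ fixing $\infty$ with the following properties.
\begin{enumerate}[label=\normalfont(\roman*)]
\item The point $0$ lies in the closure of no peripheral disk of $T_1$.
\item If $D$ is a peripheral disk of $T_1$ with $\bar D\subset V$, then $F(D)$ is a disk.
\item $F=g$ on $T\cap V$. Either $T_1=T$, or there are reflections $\xi,\xi'$ in circles such that $T_1=T\cup\xi(T)$ and $F=\xi'\circ g\circ\xi$ on $\xi(T)\cap V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $T$ is a carpet, its closed peripheral disks are disjoint, and at most one of them, say $\bar D_0$, contains $0$. Collapse each of the others to a point. By Moore's theorem \cite[Section 25]{Dav86} the quotient is a sphere, and by the Sch\"onflies theorem we may take the image of $\bar D_0$, if present, to be round. Choose a small circle about the image of $0$ that avoids the countably many collapsed points. The points of $T$ whose images lie on or inside this circle form a carpet, which is a neighborhood of $0$ in $T$ contained in the domain of $g$. An embedding of a carpet in $\Chat$ extends to a homeomorphism of $\Chat$; see \cite{Why58} and \cite[Section 5]{Bon11}. So there is a homeomorphism $G$ of $\Chat$ that agrees with $g$ on this neighborhood.

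The image of the neighborhood is a neighborhood of $0$ in $T'$. Hence $G(V_0\cap T)=G(V_0)\cap T'$ for a small disk $V_0$ about $0$. In particular, $G$ maps every peripheral disk whose closure lies in $V_0$ onto a peripheral disk of $T'$. If there is no $D_0$, set $T_1=T$ and $F=G$ near $0$.

Suppose that $0\in\partial D_0$. The connected set $V_0\cap D_0$ is mapped into one peripheral disk $D_0'$ of $T'$. The same argument for $G^{-1}$ shows that, for $z$ near $0$, we have $z\in D_0$ if and only if $G(z)\in D_0'$. Let $\xi,\xi'$ be the reflections in $\partial D_0,\partial D_0'$. The peripheral disks of $T_1=T\cup\xi(T)$ are the disks $D$ and $\xi(D)$, where $D\ne D_0$ is peripheral for $T$. Thus (i) holds. Near $0$, set $F=G$ outside $D_0$ and $F=\xi'\circ G\circ\xi$ in $D_0$. This is a continuous injection.

In both cases, restrict $F$ to a small closed disk $\bar V$ about $0$ and extend it to a homeomorphism of $\C$ by the Sch\"onflies theorem.
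\end{proof}

\section{A length--area inequality}\label{sec:length}

\subsection{Regular maps}
Let $F$ be an embedding of a $\sigma$-compact set $Y\subset\Chat$ into $\Chat$. We say that $F$ is \emph{$\Lambda$-regular on $Y$} if the following holds for all M\"obius maps $\alpha,\alpha'$, with $F_1=\alpha'\circ F\circ\alpha^{-1}$. For every $\varepsilon>0$ and every Borel set $Z\subset\alpha(Y)$ such that $Z$ and $F_1(Z)$ are bounded in $\C$, one can write $Z$ as a countable union of sets $W_j$ with
\begin{equation}\label{reg}
\sum_j\diam(W_j)\,\diam(F_1(W_j))\le\Lambda\,|Z|^{1/2}\,|F_1(Z)|^{1/2}+\varepsilon .
\end{equation}

\begin{lemma}\label{lem:reg}
Being $\Lambda$-regular is preserved by restriction and by composition with M\"obius maps on either side. Every embedding is $\Lambda$-regular on countable sets. If an embedding is $\Lambda$-regular on each of countably many sets, then it is $\Lambda$-regular on their union.
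\end{lemma}

\begin{proof}
The first two statements are immediate. For the third, split $Z$ into disjoint Borel pieces, each corresponding to one of the given sets. Apply \eqref{reg} to the $k$-th piece with error $2^{-k}\varepsilon$, and sum using the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Quasiconformal maps are regular}
The next proof adapts the covering arguments of \cite{HK95,BKR07}. The treatment of the null set is in the spirit of \cite{KK03}; see \cite{Nta24} for related results in Euclidean domains. What matters here is that separated points of a Schottky set are the centers of disjoint disks \emph{in the plane}. So planar area controls the covering even if the Schottky set has area zero.

\begin{proposition}\label{prop:reg}
Let $\phi\colon X\to T$ and $\psi\colon X'\to T'$ be $\eta$-quasisymmetric homeomorphisms onto Schottky sets. Let $f$ be a homeomorphism from an open set $U\subset X$ onto an open subset of $X'$ that satisfies \eqref{Q}. Then $\psi\circ f\circ\phi^{-1}$ is $\Lambda$-regular on $\phi(U)$, where $\Lambda$ depends only on $\eta$ and $H$.
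\end{proposition}

\begin{proof}
Fix M\"obius maps $\alpha,\alpha'$ and put $\Phi=\alpha\circ\phi$, $\Psi=\alpha'\circ\psi$ and $F_1=\Psi\circ f\circ\Phi^{-1}$. We first prove the following claim.

\emph{Let $k\ge1$, let $E\subset U$ be a set on which $h_f\le k$, and let $G,G'\subset\C$ be bounded open sets containing $\Phi(E)$ and $\Psi(f(E))$, respectively. Then $\Phi(E)$ is a countable union of sets $W_j$ with}
\begin{equation}\label{claim}
\sum_j\diam(W_j)\diam(F_1(W_j))\le C(\eta,k)\,|G|^{1/2}|G'|^{1/2}.
\end{equation}

For $x\in E$ there are arbitrarily small $r$ with $L_f(x,r)\le2k\,l_f(x,r)$. For such $r$ let $B$ be the closed ball in $X$ with center $x$ and radius $r$, and define
\begin{align*}
a&=\inf\{|\Phi(x)-\Phi(y)|:y\in X,\ d(x,y)\ge r\},\\
b&=\inf\{|\Psi(f(x))-\Psi(y')|:y'\in X',\ d'(f(x),y')\ge l_f(x,r)\}.
\end{align*}
These numbers are positive and tend to $0$ with $r$. The maps $\phi,\psi$ are $\eta$-quasisymmetric, and $\alpha,\alpha'$ are conformal or anticonformal. Hence for small $r$ we have $B\subset U$ and
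\begin{equation}\label{round}
\Phi(B)\subset\bar B(\Phi(x),2\eta(1)a),\qquad \Psi(f(B))\subset\bar B(\Psi(f(x)),2\eta(2k)b).
\end{equation}
For each $x\in E$ fix such a radius $r=r(x)\le1$, so small that also $B(\Phi(x),a)\subset G$ and $B(\Psi(f(x)),b)\subset G'$.

Say that $x$ has \emph{class} $n$ if $2^{-n-1}<r(x)\le2^{-n}$. Go through the classes $n=0,1,2,\dots$ in order. In each class, keep selecting points that lie in none of the balls $B$ of the points selected earlier. Points selected in class $n$ are more than $2^{-n-1}$ apart, so each class is exhausted after finitely many steps. We obtain points $x_j$, with associated data $r_j,B_j,a_j,b_j$, such that the balls $B_j$ cover $E$.

Selected points of different classes satisfy
\begin{equation}\label{sep}
d(x_i,x_j)>\max\{r_i,r_j\}.
\end{equation}
By \ref{q3}, there is $N=N(\eta)$ such that each selected point of class $n$ has fewer than $N$ others of that class within distance $2^{-n}$. So we can color the points with $N$ colors in such a way that \eqref{sep} holds for any two points of the same color. For such a pair we also have $d'(f(x_i),f(x_j))\ge\max\{l_f(x_i,r_i),l_f(x_j,r_j)\}$. Therefore
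\[
|\Phi(x_i)-\Phi(x_j)|\ge\max\{a_i,a_j\},\qquad |\Psi(f(x_i))-\Psi(f(x_j))|\ge\max\{b_i,b_j\}.
\]
Thus the disks $B(\Phi(x_j),a_j/2)$ of one color are disjoint, and so are the disks $B(\Psi(f(x_j)),b_j/2)$. It follows that
\[
\sum_j a_j^2\le CN|G|,\qquad \sum_j b_j^2\le CN|G'|.
\]
With $W_j=\Phi(B_j\cap E)$, the estimate \eqref{claim} follows from \eqref{round} and the Cauchy--Schwarz inequality.

Now let $Z$ and $\varepsilon$ be as in \eqref{reg}. By \eqref{Q}, $\Phi^{-1}(Z)$ is the union of a set $E_0$ on which $h_f\le H$, of null sets $E_k$, $k\ge1$, on which $h_f\le k$, and of a countable set. For $E_0$, apply the claim with open sets $G\supset Z$ and $G'\supset F_1(Z)$ whose areas are close to $|Z|$ and $|F_1(Z)|$. For $E_k$, apply it with a fixed $G'$ and with $|G|$ so small that the right side of \eqref{claim} is below $2^{-k-1}\varepsilon$. Cover the countable set by singletons. This gives \eqref{reg} with $\Lambda=C(\eta,H)$.
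\end{proof}

\section{Geometry of annuli and disks}

\subsection{Relative width}
In this section all annuli are closed and centered at $0$. The \emph{width} of $A=\{\varrho_1\le|w|\le\varrho_2\}$ is $w_A=\log(\varrho_2/\varrho_1)$. For a disk $P$, let $w_A(P)$ be the length of the interval $\{\log|w|:w\in\bar P\cap A\}$, which may be empty. We say that $P$ \emph{crosses} $A$ if $\bar P$ meets both boundary circles of $A$. If $w_A(P)>0$, then $P$ crosses a subannulus of $A$ of width $w_A(P)$.

\begin{lemma}\label{lem:sums}
Let $\mathcal P$ be a family of disjoint disks.
\begin{enumerate}[label=\normalfont(\roman*)]
\item The sum of $\min\{\diam P,r\}^2$ over the disks $P\in\mathcal P$ that meet $B(c,r)$ is at most $Cr^2$.
\item If $\beta\ge1$ and $w_A(P)\le\beta$ for all $P\in\mathcal P$, then $\sum_{P\in\mathcal P}w_A(P)^2\le C\beta\,w_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each disk in (i) contains a disk of diameter $\min\{\diam P,r\}$ lying in $B(c,2r)$. Comparing areas proves (i).

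For (ii), let $\mu$ be the measure with density $|w|^{-2}$, so that $\mu(A)=2\pi w_A$. Put $s=w_A(P)$ and assume $s>0$. Then $P\cap A$ contains a disk having a radial segment of logarithmic length $s$ as a diameter. After a rotation and a scaling, this segment is $[e^{-s/2},e^{s/2}]$, and the disk is
\[
\{e^{t+i\omega}:\cos\omega>\cosh t/\cosh(s/2)\}.
\]
For $|t|\le s/4$ the range of $\omega$ has length at least $C^{-1}\min\{s,1\}$. Hence $s^2\le C\beta\,\mu(P\cap A)$, and we sum over $P$.
\end{proof}

\subsection{Reflection in at most two disks}
Let $\mathcal B$ be a set of at most two disjoint disks with distinct boundaries. Denote by $\Gamma(\mathcal B)$ the group generated by the reflections in their boundary circles, and put $Q(\mathcal B)=\Chat\setminus\bigcup\mathcal B$. If $\mathcal B$ has two elements, then up to a M\"obius map $Q(\mathcal B)$ is a closed round annulus, or a closed strip together with $\infty$. In all cases the sets $\gamma(Q(\mathcal B))$, $\gamma\in\Gamma(\mathcal B)$, have disjoint interiors and cover $\Chat$ except for at most two points.

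Suppose that a homeomorphism $F$ of $\Chat$ maps the disks of $\mathcal B$ onto disks, forming a set $\mathcal B'$. Let $\gamma\mapsto\gamma'$ be the induced isomorphism from $\Gamma(\mathcal B)$ to $\Gamma(\mathcal B')$. Then
\begin{equation}\label{ext}
\widetilde F=\gamma'\circ F\circ\gamma^{-1}\quad\text{on }\gamma(Q(\mathcal B)),\qquad\gamma\in\Gamma(\mathcal B),
\end{equation}
determines a homeomorphism $\widetilde F$ of $\Chat$. Indeed, the formulas agree on common boundary circles. Continuity at the accumulation points of the tiles is clear in the annulus and strip models.

The next statement is a sequential form of the main geometric result of \cite[Section 4]{Nta25}. We give a proof because we allow tangent disks and one additional disk that may overlap the others.

\begin{proposition}[Removal of bridges]\label{prop:bridges}
For $n\in\mathbb N$ let $A_n$ be an annulus, with $w_{A_n}\to\infty$. Let $\mathcal P_n$ be a family of disjoint disks with distinct boundaries that contain neither $0$ nor $\infty$. Let $O_n$ be empty or a disk. Assume that $\bar O_n\cap A_n=\emptyset$, and that $O_n$ is disjoint from every member of $\mathcal P_n$ whose closure meets $A_n$.

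Then, after passing to a subsequence, there exist $\beta\ge1$, subannuli $A_n^*\subset A_n$ with $w_{A_n^*}\to\infty$, and sets $\mathcal B_n\subset\mathcal P_n$ of at most two disks crossing $A_n^*$, such that
\[
w_{A_n^*}(\gamma(P))\le\beta\quad\text{for all }\gamma\in\Gamma(\mathcal B_n)\text{ and }P\in(\mathcal P_n\setminus\mathcal B_n)\cup\{O_n\}.
\]
\end{proposition}

\begin{proof}
We use the following observation. Consider annuli with widths tending to infinity, scaled so that their radii are $1/R_n$ and $R_n$. Disks that cross these annuli and contain neither $0$ nor $\infty$ converge, along a subsequence, to a half-plane with $0$ on its boundary. Disjoint disks have disjoint limits, so three disjoint disks cannot all behave in this way.

Let $k$ be the largest integer such that, along some subsequence, there are subannuli $A_n^*\subset A_n$ with widths tending to infinity that are crossed by $k$ members of $\mathcal P_n$. By the observation, $k\le2$. Pass to that subsequence and let $\mathcal B_n$ consist of those $k$ disks.

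Suppose that no $\beta$ works. Along a further subsequence, there are $\gamma$ and $P$ as in the statement such that $\gamma(P)$ crosses subannuli of $A_n^*$ with widths tending to infinity. We scale these subannuli as above, suppress the index $n$, and pass to subsequences freely. The disks of $\mathcal B$ also cross these subannuli, so they converge to half-planes with $0$ on the boundary.

If $\gamma$ is the identity, then $\bar P$ meets $A$, so $P\in\mathcal P\setminus\mathcal B$. This contradicts the maximality of $k$ and settles the case $k=0$.

Let $k=1$ and let $\gamma$ be the nontrivial element of $\Gamma(\mathcal B)$. Then $\gamma$ converges to the reflection in a line through $0$. Since $\gamma(P)$ contains points tending to $0$ and to $\infty$, so does $P$. Hence $P$ crosses subannuli of $A^*$ with widths tending to infinity, and we are back in the previous case.

Finally let $k=2$ and $\mathcal B=\{D_1,D_2\}$, with reflections $\xi_1,\xi_2$. Write $\gamma=\xi_{i_1}\cdots\xi_{i_s}$ as a reduced word with $s\ge1$. Let $i$ be the index different from $i_s$, and put
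\[
\gamma_0=\xi_{i_1}\cdots\xi_{i_{s-1}},\qquad K=\gamma_0(D_{i_s}),\qquad L=\gamma_0(D_i).
\]
The disk $P$ is disjoint from $D_1$ and $D_2$, so $\gamma(P)\subset K\subset D_{i_1}$. By the observation, $\gamma(P)$ and $K$ converge to one and the same half-plane $\Pi$.

The disk $L$ is disjoint from $K$. It also contains one of $D_1,D_2$. Indeed, $L=D_i$ if $s=1$. If $s\ge2$, then $i=i_{s-1}$, and the complement of $L$ is $\xi_{i_1}\cdots\xi_{i_{s-2}}(\bar D_{i_{s-1}})\subset\bar D_{i_1}$. Therefore $L$ converges to the half-plane opposite to $\Pi$.

The reflection in $\partial K$ is $\gamma_0\xi_{i_s}\gamma_0^{-1}$, and it maps $L$ onto $\gamma(D_i)$. Hence $\gamma(D_i)$ converges to $\Pi$. This is impossible, because $\gamma(D_i)$ and $\gamma(P)$ are disjoint.
\end{proof}

\section{The distortion estimate}

We now combine the last two sections. In the following statement the sets $O$ and $O'$ are needed only for Theorem \ref{local}.

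\begin{proposition}\label{prop:dist}
For each $\Lambda\ge1$ there exists $H_1\ge1$ with the following property. Let $F$ be a homeomorphism of $\Chat$ fixing $\infty$. Let $\mathcal D$ be a family of disjoint disks with distinct boundaries, not containing $\infty$, each of which is mapped by $F$ onto a disk. Let $O,O'$ be both empty, or disks with $F(O)\subset O'$. Assume that $F$ is $\Lambda$-regular on
\[
Y=\Chat\setminus\Big(O\cup\bigcup\mathcal D\Big).
\]
Let $x,y,z\in\C\setminus\bigcup\mathcal D$ be distinct points with $|x-y|\le|x-z|$, and let $x',y',z'$ be their images. Put $B'=\bar B(x',|x'-y'|)$ and assume that
\begin{equation}\label{far}
\bar{O'}\cap B'=\emptyset,\quad\text{and}\quad F(D)\cap O'=\emptyset\ \text{ for all }D\in\mathcal D\text{ with }F(\bar D)\cap B'\ne\emptyset.
\end{equation}
Then $|x'-y'|\le H_1|x'-z'|$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence of configurations with the same $\Lambda$ for which $|x'-y'|/|x'-z'|\to\infty$. We omit the index and translate so that $x'=0$.

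\emph{Step 1: Reflection.} Apply Proposition \ref{prop:bridges} to the annuli $\{|z'|\le|w|\le|y'|\}$, the families $\{F(D):D\in\mathcal D\}$ and the sets $O'$. Its hypotheses hold by \eqref{far}. Along a subsequence we obtain a constant $\beta$, subannuli
\[
A=\{\varrho\le|w|\le\varrho e^m\},\qquad m\to\infty,
\]
and sets $\mathcal B'$ of at most two disks. We may assume that $m\ge1$. Let $\mathcal B\subset\mathcal D$ consist of the preimages of the disks in $\mathcal B'$. They are disjoint from $O$, by \eqref{far}. Put $\Gamma=\Gamma(\mathcal B)$ and define $\widetilde F$ by \eqref{ext}. Note that $\widetilde F$ agrees with $F$ at $x,y,z$ and $\infty$.

We call the following disks \emph{holes}:
\[
P=\gamma(D),\quad D\in\mathcal D\setminus\mathcal B,\qquad\text{and}\qquad P=\gamma(O),\qquad\text{where }\gamma\in\Gamma.
\]
To these we associate the disks $P'=\gamma'(F(D))$ and $P'=\gamma'(O')$, respectively. Then
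\[
\widetilde F(P)\subset P'\qquad\text{and}\qquad w_A(P')\le\beta.
\]
The holes of each of the two types are pairwise disjoint, and so are the associated disks of each type.

The set $\widetilde Y$ of points that lie in no hole is contained in $\bigcup_{\gamma\in\Gamma}\gamma(Y)$, apart from at most two points. By \eqref{ext} and Lemma \ref{lem:reg}, the map $\widetilde F$ is $\Lambda$-regular on $\widetilde Y$.

\emph{Step 2: A family of circles.} Put $r=|x-z|$. We choose a point $c$ and an interval $I\subset(0,r)$ of length at least $0.03r$ such that, for each $t\in I$, the circle $C_t=\partial B(c,t)$ separates $x$ from $z$ and also separates $y$ from $\infty$.

If $|y-z|\le r/4$, take $c=z$ and $I=(r/4,r)$. Otherwise take $c=(x+y)/2$ and $I=(r/2,0.53r)$. In the second case $|c-x|=|c-y|\le r/2$, while
\[
|c-z|^2=\frac{|x-z|^2+|y-z|^2}{2}-\frac{|x-y|^2}{4}>\frac{9r^2}{32}>(0.53r)^2,
\]
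as required.

Define continuous functions on $\Chat$ by
\[
u(w)=\min\{\max\{\log(|w|/\varrho),0\},m\},\qquad v=u\circ\widetilde F.
\]
Since $\widetilde F$ is a homeomorphism, the sets $\{v=0\}$ and $\{v=m\}$ are connected. The first contains $x$ and $z$, and the second contains $y$ and $\infty$. So both meet $C_t$, and
\begin{equation}\label{onto}
v(C_t)=[0,m]\qquad\text{for every }t\in I.
\end{equation}

\emph{Step 3: Length and area.} Partition $A$ into at most $2m$ concentric annular Borel sets $R_k$, each of width at most $1$. If $\varrho_k$ is the inner radius of $R_k$, then $u$ is $\varrho_k^{-1}$-Lipschitz on $R_k$ and $|R_k|\le C\varrho_k^2$. Put
\[
Z_k=\widetilde Y\cap B(c,r)\cap\widetilde F^{-1}(R_k).
\]
By \eqref{reg}, we can write $Z_k=\bigcup_jW_{kj}$ with
\[
\sum_j\diam(W_{kj})\,\osc_{W_{kj}}v\le C\Lambda|Z_k|^{1/2}+r/m .
\]
The sets $Z_k$ are disjoint subsets of $B(c,r)$. Summing over $k$ and using the Cauchy--Schwarz inequality, we obtain
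\begin{equation}\label{est1}
\sum_{k,j}\diam(W_{kj})\,\osc_{W_{kj}}v\le C\Lambda r\sqrt m .
\end{equation}
For a hole $P$ we have $\osc_Pv\le w_A(P')$. Apply Lemma \ref{lem:sums} to each of the two types of holes and use the Cauchy--Schwarz inequality again. This gives
\begin{equation}\label{est2}
\sum_{P\cap B(c,r)\ne\emptyset}\min\{\diam P,r\}\,\osc_Pv\le Cr\sqrt{\beta m}.
\end{equation}

Every point of $B(c,r)$ at which $0<v<m$ lies in a hole or in one of the sets $W_{kj}$. Hence, by \eqref{onto}, for each $t\in I$ we have
\[
m\le\sum_{W_{kj}\cap C_t\ne\emptyset}\osc_{W_{kj}}v+\sum_{P\cap C_t\ne\emptyset}\osc_Pv .
\]
For any set $W$, the values $t\in I$ for which $C_t$ meets $W$ lie in an interval of length at most $\min\{\diam W,r\}$. Integrating over $I$ and using \eqref{est1} and \eqref{est2}, we find
\[
0.03\,rm\le C(\Lambda+\sqrt\beta)\,r\sqrt m .
\]
Since $\Lambda$ and $\beta$ are fixed along the sequence, this contradicts $m\to\infty$.
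\end{proof}

\section{Proofs of the main results}

Let $\phi\colon X\to T$ and $\psi\colon X'\to T'$ be $\eta$-quasisymmetric homeomorphisms onto Schottky sets, and put $g=\psi\circ f\circ\phi^{-1}$. In both theorems, Proposition \ref{prop:reg} shows that $g$ is $\Lambda$-regular on its domain, with $\Lambda=\Lambda(\eta,H)$. Let $H_1$ be the constant that Proposition \ref{prop:dist} provides for this $\Lambda$.

\begin{proof}[Proof of Theorem \ref{main}]
After composing $\phi$ and $\psi$ with rotations of the sphere, we may assume that $\infty\in T$ and $g(\infty)=\infty$. Extend $g$ to a homeomorphism $F$ of $\Chat$ by Lemma \ref{lem:global}. Apply Proposition \ref{prop:dist} with $\mathcal D$ equal to the family of all peripheral disks of $T$, and with $O=O'=\emptyset$. For all $x,y,z\in T\cap\C$ we obtain
\begin{equation}\label{weak}
|x-y|\le|x-z|\quad\Longrightarrow\quad|g(x)-g(y)|\le H_1|g(x)-g(z)|.
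\end{equation}
The set $T\cap\C$ is the increasing union of the sets $T\cap B(0,n)$, so it is path connected. By \ref{q2}, $g$ is quasisymmetric on $T\cap\C$ in the Euclidean metric, with a distortion function depending only on $H_1$. By \ref{q1} and continuity at $\infty$, it is quasi-M\"obius on $T$, quantitatively. Hence $f=\psi^{-1}\circ g\circ\phi$ is $\theta$-quasi-M\"obius, with $\theta$ depending only on $\eta$ and $H$. Since $X$ and $X'$ are bounded, $f$ is quasisymmetric by \ref{q1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
After rotations, we may assume that the given point corresponds to $0\in T$ and that $g(0)=0$. Let $T_1$, $V$ and $F$ be as in Lemma \ref{lem:local}. By part (iii) of that lemma and Lemma \ref{lem:reg}, $F$ is $\Lambda$-regular on $T_1\cap V$.

No closed peripheral disk of $T_1$ contains $0$, and only finitely many exceed any given spherical diameter. This has the following consequence.
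\begin{itemize}
\item[($*$)] Each neighborhood of $0$ contains all closed peripheral disks of $T_1$ that meet a sufficiently small neighborhood of $0$.
\end{itemize}
Choose $s>0$ such that $\bar B(0,s)$ and all closed peripheral disks meeting it lie in $V$. Let $\mathcal D$ be the family of peripheral disks of $T_1$ that meet $\bar B(0,s)$. Each of them is mapped by $F$ onto a disk. Choose $s'>0$ with $\bar B(0,s')\subset F(\bar B(0,s))$, and put
\[
O=\Chat\setminus\bar B(0,s),\qquad O'=\Chat\setminus\bar B(0,s').
\]
Then $F(O)\subset O'$, and the set $Y$ of Proposition \ref{prop:dist} equals $T_1\cap\bar B(0,s)$.

By ($*$), there is $\delta\in(0,s'/3)$ such that $F(D)\subset B(0,s')$ whenever $D\in\mathcal D$ and $F(\bar D)$ meets $B(0,3\delta)$. Choose $\varepsilon\in(0,s)$ with $F(B(0,\varepsilon))\subset B(0,\delta)$. If $x,y,z\in T\cap B(0,\varepsilon)$, then the disk $B'$ of Proposition \ref{prop:dist} lies in $B(0,3\delta)$, so \eqref{far} holds. Therefore \eqref{weak} holds on the path connected set $T\cap B(0,\varepsilon)$.

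By \ref{q2}, $g$ is quasisymmetric on this set, with a distortion function depending only on $H_1$. Near $0$ the Euclidean and spherical metrics are comparable with an absolute constant. Composing with $\phi$ and $\psi^{-1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:planar}]
By \cite[Theorem 1.1]{Nta25}, there is a quasiconformal homeomorphism of $\Chat$, with dilatation depending only on $K$, that maps $S$ onto a Schottky set. Since $S$ is connected, it contains three points whose mutual spherical distances are at least half of its spherical diameter. We postcompose with a M\"obius map that sends their images to $0,1,\infty$. By \ref{q1}, $S$ is then an $\eta$-Schottky space with $\eta$ depending only on $K$. The same holds for $S'$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:square}]
The peripheral squares of $S_p$ are uniformly relatively separated uniform quasicircles. By \cite[Theorem 1.1]{Bon11}, a quasiconformal homeomorphism of $\Chat$ maps $S_p$ onto a Schottky set. This Schottky set has area zero because $S_p$ does. The same is true for $S_q$. So \eqref{Q} holds with $H=1$, and $f$ is quasisymmetric by Theorem \ref{main}. Bonk and Merenkov proved that $S_p$ and $S_q$ are quasisymmetrically equivalent only if $p=q$ \cite{BM13}, and that every quasisymmetric self-map of $S_p$ is an isometry \cite{BM20}.
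\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
The peripheral circles of a carpet boundary of a hyperbolic group are uniformly relatively separated uniform quasicircles \cite[Proposition 1.4]{Bon11}. These properties persist under a quasisymmetric embedding in $\Chat$. By \cite[Theorem 1.1]{Bon11}, both boundaries are Schottky spaces, so Theorems \ref{main} and \ref{local} apply.
\end{proof}

\end{document}
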